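\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bk}{\mathbf k}
\newcommand{\bx}{\mathbf x}
\newcommand{\bq}{\mathbf q}
\newcommand{\bS}{\mathbf S}
\newcommand{\sL}{\mathsf L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}

\title{An interacting fixed point with anomalous exponents\\ for a short-range Fermionic Hamiltonian in three dimensions}
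\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I construct a nontrivial fixed point of the Fermionic Polchinski equation whose kinetic term is a differential operator, and prove that it describes the ground state of a self-adjoint Hamiltonian with short-range interactions in three space dimensions. When four parameters are tuned, all correlation functions have a scaling limit. The limit is reflection positive, is not quasi-free, and is covariant under all dilations, with a positive anomalous dimension and an anomalous dynamical exponent.
\end{abstract}

\tableofcontents

\section{Introduction}

In rescaled variables, and with anomalous dimensions allowed, the Polchinski equation \cite{Pol} for a Fermionic field $\Psi$ reads
\begin{equation}\label{eq:pol}
\partial_tV=\tfrac12\ip{\partial}{\mathsf C\partial}V+\tfrac12\ip{\partial V}{\mathsf C\partial V}
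-\ip{\partial V}{(X-(1-K)A^{-1}Y)\Psi}+\tfrac12\ip{\Psi}{Y\Psi}.
\end{equation}
Here $A$ is the kinetic operator, $K$ is an ultraviolet cutoff, and $e^V$ is the weight of the theory relative to the Gaussian integration with covariance $KA^{-1}$. The operator $X$ generates dilations, $Y$ is the rate at which $A$ is renormalized, and $\mathsf C$ is the infinitesimal propagator; they are written out in \eqref{eq:XYC}. Fixed points of \eqref{eq:pol} are expected to describe the critical points of systems with local interactions.

Greenblatt \cite{Gre} constructed a nontrivial fixed point of the Fermionic Polchinski equation for the model of \cite{GMR}. There, as in the earlier work \cite{GK}, $A$ contains a fractional power of the Laplacian, chosen to make the quartic term almost marginal. This supplies a small parameter, at a price. The model has long-range couplings from the outset, and the dimension of its field is the one put in by hand \cite{GMRS}. The model of \cite{GMR,Gre} is also not reflection positive. The question behind these works is whether such fixed points occur in ordinary quantum systems: can a Hamiltonian with short-range interactions, in more than one space dimension, be proved to have an interacting scale-invariant ground state with anomalous exponents?

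I show that it can, in three space dimensions. The model consists of $n$ copies of a two-component Fermion with a cubic band touching, for which quartic interactions are marginal. The fixed point comes from two facts about a single copy. Its one-loop beta function vanishes identically, as for a Luttinger liquid. Unlike that of a Luttinger liquid, its two-loop beta function is strictly positive. A coupling between the copies restores a one-loop term of order $1/n$, and the two terms balance at a coupling of order $1/n$. The Fermionic expansions converge in a ball whose radius does not depend on $n$, so this balance can be turned into a proof.

The model and the theorem are stated in Section~\ref{sec:model}. Sections~\ref{sec:RG} and~\ref{sec:loc} set up the renormalization group with estimates uniform in $n$. Section~\ref{sec:beta} computes the flow of the marginal couplings. Section~\ref{sec:FP} constructs the fixed point and a trajectory converging to it, and Section~\ref{sec:corr} deals with the correlation functions.

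\medskip

Let me compare this with earlier work. Anomalous exponents for short-range Fermionic Hamiltonians are well understood in one space dimension \cite{BGPS}. In the constructions of semimetallic ground states in two and three dimensions \cite{GM,Mas} the interaction is irrelevant and the exponents are the free ones. The failure of Fermi liquid behavior proved in \cite{AMR} concerns positive temperature and does not involve a fixed point. The Bosonic fixed points of \cite{BMS,Sla} have fractional kinetic terms. For a local theory, the closest result that I know is the construction of the ultraviolet limit of the massive Euclidean Gross--Neveu model in three dimensions, with many flavors, reported in \cite{CFMS}. I know of no earlier nonperturbative construction of an interacting scaling limit with anomalous exponents for a short-range Fermionic Hamiltonian above one space dimension.

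Several ingredients are borrowed. Balancing a small one-loop term against a two-loop term is the mechanism of Caswell \cite{Cas} and Banks and Zaks \cite{BZ}. Four-Fermion interactions with cubic dispersion were studied at a formal level in \cite{AH,DMW}. Coupling many copies through a bilinear is familiar from the cubic and MN models \cite{OS}, and the cancellations in Section~\ref{sec:beta} are relatives of those in \cite{DL}. The isotropic form of \eqref{eq:pol} is in \cite[Appendix~A]{Son}. As in \cite{Gre}, I treat kernels as functionals, so that no derivative labels are needed.

\section{The model and the main result}\label{sec:model}

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and let
\[
h(\bk)=|\bk|^2\,\sigma\cdot\bk ,\qquad \bk\in\bR^3 .
\]
Fix a radial function $0\le\chi\le1$ of Gevrey class $2$, equal to $1$ for $|\bk|\le1$ and to $0$ for $|\bk|\ge2$. On a torus of side $\sL$ with antiperiodic boundary conditions, let $a_{i,\bk}$, $i=1,\dots,n$, be two-component Fermionic annihilation operators. Put
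\[
\psi_i(\bx)=\sL^{-3/2}\sum_{\bk}\chi(\bk)e^{i\bk\cdot\bx}a_{i,\bk},\qquad N_i=\psi_i^*\psi_i,\qquad \bS_i=\psi_i^*\sigma\psi_i .
\]
For real $\nu$ and $u=(g,\lambda,\kappa)$ the Hamiltonian is
\begin{gather}
H=\sum_{i,\bk}a_{i,\bk}^*h(\bk)a_{i,\bk}+\int\Big[\nu\sum_i\psi_i^*\,\sigma\cdot(-i\nabla)\psi_i+P_u\Big]d^3\bx,\label{eq:H}\\
P_u=\frac g2\sum_iN_i^2+\frac\lambda{2n}\Big(\sum_iN_i\Big)^2+\frac\kappa{2n}\Big(\sum_i\bS_i\Big)^2 .\label{eq:P}
\end{gather}
Operator products in the integral are totally antisymmetrized (Weyl ordered). The kinetic energy is a differential operator, and the kernel of the interaction decays like a stretched exponential. Modes with $\chi(\bk)=0$ decouple and are dropped, so $H$ is a finite Hermitian matrix.

Write $x=(\tau,\bx)$, and let $\cG_m^{\beta,\sL}(x_1,\dots,x_m)$ be the time-ordered Gibbs expectation, at inverse temperature $\beta$, of $m$ fields $e^{\tau H}\psi_i(\bx)e^{-\tau H}$ or $e^{\tau H}\psi_i^*(\bx)e^{-\tau H}$. Component indices are suppressed, and the functions are extended antiperiodically to $\bR^{4m}$.

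\begin{theorem}\label{thm:main}
There are constants $\alpha_1,\alpha,b>0$ with the following property. For every sufficiently large $n$ there are real $\nu,g,\lambda,\kappa=O(1/n)$ and exponents
\begin{equation}\label{eq:exponents}
\eta=\frac{\alpha_1+o(1)}{(\pi^2bn)^2},\qquad z=3+\frac{\alpha+o(1)}{(\pi^2bn)^2},\qquad\Delta=\frac{3+\eta}2
\end{equation}
such that the following statements hold, all limits being limits of tempered distributions.
\begin{enumerate}
\item The limits $\cG_m=\lim_{\beta,\sL\to\infty}\cG_m^{\beta,\sL}$ exist.
\item For some $a_1,a_2>0$ and every $m$, the scaling limit
\[
\cS_m(x_1,\dots,x_m)=\lim_{s\to\infty}(a_1s^\Delta)^m\,\cG_m(a_2s^z\tau_1,s\bx_1;\dots;a_2s^z\tau_m,s\bx_m)
\]
exists. The $\cS_m$ are invariant under translations and spatial rotations, are reflection positive in $\tau$, and satisfy, for all $s>0$,
\begin{equation}\label{eq:cov}
\cS_m(s^z\tau_1,s\bx_1;\dots;s^z\tau_m,s\bx_m)=s^{-m\Delta}\cS_m(x_1,\dots,x_m).
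\end{equation}
\item $\cS_2\ne0$, and the truncated part of $\cS_4$ does not vanish identically at distinct times.
\item Equation~\eqref{eq:pol}, with these exponents, has a fixed point $V^*\neq0$. The effective potentials of $H$ converge to $V^*$, and the $\cS_m$ are its correlation functions.
\end{enumerate}
\end{theorem}

In particular $\hat\cS_2(s^z\omega,s\bk)=s^{\eta-z}\hat\cS_2(\omega,\bk)$ with $\eta>0$. Any quasiparticle weight therefore vanishes like $|\bk|^\eta$ at the node, as it does at the Fermi points of a Luttinger liquid.

The proof makes the following approximate flow precise. With $t$ the logarithm of the length scale, and for $\kappa$ close to $g$,
\begin{equation}\label{eq:trunc}
\frac{dg}{dt}\simeq\frac{g\kappa}{\pi^2n}+bg^3,\qquad
\frac{d\lambda}{dt}\simeq-\frac{\kappa^2}{2\pi^2n}+\alpha g^2\lambda,\qquad
\frac{d\kappa}{dt}\simeq\frac{\kappa(g-\kappa)}{3\pi^2}.
\end{equation}
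The right hand sides vanish at
\begin{equation}\label{eq:approx}
ng=n\kappa=\bar g:=-\frac1{\pi^2b},\qquad n\lambda=\bar\lambda:=\frac1{2\pi^2\alpha}.
\end{equation}
All three directions are unstable there, as is $\nu$. This is why four parameters are tuned.

\section{Kernels, norms and the renormalization group map}\label{sec:RG}

Constants never depend on $n$. From Section~\ref{sec:normal} on they may depend on a rescaling factor $L$, which is fixed once and for all.

\subsection{Potentials and observables}

Let $\Psi=(\psi,\bar\psi)$ be the Grassmann field. Define the symmetric pairing $\ip\Psi{\Psi'}=\sum_i\int(\bar\psi_i\psi_i'+\bar\psi_i'\psi_i)$, and define the gradient by $\delta V=\ip{\delta\Psi}{\partial V}$. I use plane waves $e^{-i\omega\tau+i\bk\cdot\bx}$ and write $p=(\omega,\bk)$. A Fourier multiplier $F$ acts on $\psi$, and its transpose acts on $\bar\psi$. Convolution with the Gaussian integration of covariance $F$ is $\mu_F*=\exp\frac12\ip\partial{F\partial}$. All multipliers below have the form $f_0(p)+f_1(p)\sigma\cdot\bk$, so they commute.

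The kinetic operator is $A=-i\omega+h(\bk)$. Let $|p|_*=(\omega^2+|\bk|^6)^{1/6}$. Let $0\le K\le1$ be a Gevrey-2 function of $\omega^2+|\bk|^6$, equal to $1$ for $|p|_*\le\frac12$ and supported in $B=\{|p|_*\le1\}$. Compactly supported Gevrey-2 symbols have kernels bounded by $Ce^{-c|x|^{1/2}}$ \cite[Appendix~A]{GMR}.

A \emph{potential} is a sum $V=\sum_{m=2,4,\dots}V_m$ of monomials in $\Psi$ whose kernels $v_m$ are antisymmetric, translation invariant measures. Constant terms are dropped. Set
\[
\|V\|_{\rho,\gamma}=\sum_m\rho^m\max_{a_1}\sum_{a_2,\dots,a_m}\int e^{\gamma\diam(0,x_2,\dots,x_m)^{1/3}}\,|v_{m,\mathbf a}|(0,dx_2,\dots,dx_m),
\]
where the $a_j$ run over the $4n$ components of $\Psi$. One index is held fixed, so $\|\int P_u\|\le C|u|$ uniformly in $n$.

An \emph{observable} $O$ is a similar sum, constant term included, whose kernels are finite measures. For $q=0,1$ its norm $\|O\|_{\rho;q}$ is defined by summing and integrating over all arguments, with the weight $(1+\diam(0,x_1,\dots,x_m))^q$.

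Call a kernel \emph{null} if its Fourier transform vanishes on $B^m$. Except for the bare interaction and the initial observable, I work modulo null kernels and use the quotient norms. Fix a compactly supported Gevrey-2 function $\theta$, with the symmetries of $K$, that equals $1$ on $B$. Applying $\theta$ to each field does not change the class of a kernel. Hence derivatives of the field are bounded operations.

The bare interaction and all covariances are invariant under:
\begin{itemize}
\item permutations and independent phase rotations of the copies;
\item spatial rotations;
\item the map $\Psi(x)\mapsto i\Psi(-x)$;
\item the antilinear, order-reversing reflection $\psi(\tau,\bx)\leftrightarrow\bar\psi(-\tau,\bx)$.
\end{itemize}
For $j=1,2,3$, let $\cB_j$ be the real Banach space of potentials with these symmetries, with norm $\|\cdot\|_{\rho_j,j}$. The radii $\rho_j$ are chosen below, and $\|\cdot\|$ denotes the norm of $\cB_1$.

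Let $\|\Gamma\|_\gamma=\max_a\sum_{a'}\int e^{\gamma|x|^{1/3}}|\Gamma_{aa'}(x)|dx$. The following estimate is standard. Its proof and the definition of a determinant bound are recalled in Appendix~\ref{app:det}.

\begin{lemma}\label{lem:tree}
Let $\Gamma$ have determinant bound $\delta$, and let $\rho'=\rho-\delta-2>0$. The term of order $k$ in $V$ of $\log\mu_\Gamma*e^V$ has $\|\cdot\|_{\rho',\gamma}$ norm at most $\|\Gamma\|_\gamma^{k-1}\|V\|_{\rho,\gamma}^k$. For $\gamma\geq1$, the term of order $k$ of $\mu_\Gamma*(e^VO)/\mu_\Gamma*e^V$ has $\|\cdot\|_{\rho';q}$ norm at most $(C\|\Gamma\|_\gamma\|V\|_{\rho,\gamma})^k\|O\|_{\rho;q}$.
\end{lemma}

\subsection{The renormalization group map}

For $s\ge1$ and small $\boldsymbol\eta=(\eta_1,\eta_2)\in\bR^2$, put $z=3+\eta_1-\eta_2$, $\Delta=(3+\eta_1)/2$ and
\[
D\Psi(\tau,\bx)=s^{-\Delta}\Psi(s^{-z}\tau,\bx/s),\qquad A'=-i\omega s^{\eta_1}+s^{\eta_2}h,\qquad K'(p)=K(s^z\omega,s\bk).
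\]
If $\Psi$ has covariance $K/A$, then $D\Psi$ has covariance $K'/A'$. Define
\begin{equation}\label{eq:MQG}
M=\frac{A'}{K'A'+(1-K')A},\qquad Q=M(A'-A),\qquad\Gamma=\frac{K-MK'}A .
\end{equation}
Near $p=0$ we have $M=1$ and $\Gamma=0$. The renormalization group map and its action on observables are
\begin{equation}\label{eq:R}
R_{s,\boldsymbol\eta}V(\Psi)=\tfrac12\ip{D\Psi}{QD\Psi}+\big(\log\mu_\Gamma*e^V\big)(MD\Psi),\qquad
\cT O(\Psi)=\frac{\mu_\Gamma*(e^VO)}{\mu_\Gamma*e^V}(MD\Psi).
\end{equation}
Multiplying the Gaussian weight of covariance $K'/A'$ by $e^{\ip\Phi{Q\Phi}/2}$ changes its covariance to $K'/(MA)$. Also $M^2K'/(MA)+\Gamma=K/A$. So whenever the integrals are finite-dimensional, the expectation of $O$ with weight $e^Vd\mu_{K/A}$ equals that of $\cT O$ with weight $e^{R_{s,\boldsymbol\eta}V}d\mu_{K/A}$.

The free correlation function of \eqref{eq:H} has symbol $\chi^2/A$. For the first step I therefore replace $K$ by $\chi^2$ in $\Gamma$, and call the resulting map $R^\chi_{s,\boldsymbol\eta}$. This covariance also has finite norms $\|\Gamma\|_\gamma$ and a kernel bounded by $Ce^{-c|x|^{1/2}}$. To see this, subtract $\chi^2/(1-i\omega)$, whose kernel is explicit. The remaining symbol satisfies Gevrey-2 bounds with an extra factor $(1+|\omega|)^{-2}$.

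All these covariances have a common determinant bound $\delta$, independent of $s$ and $n$ (Appendix~\ref{app:det}). They are odd in $p$, so all tadpoles vanish: $\Gamma(x=0)=0$.

\begin{lemma}\label{lem:R}
There are radii $\rho_1<\rho_2<\rho_3$ such that, for all large $L$, the following statements hold for $(V,\boldsymbol\eta)$ in a ball independent of $n$.
\begin{enumerate}
\item $R_{L,\boldsymbol\eta}V$ is a smooth map from $\cB_1\times\bR^2$ to $\cB_3$. For $1\le s\le2L$ and $j=1,2$, $R_{s,\boldsymbol\eta}V$ is a smooth function of $s$, $\boldsymbol\eta$ and $V\in\cB_{j+1}$ with values in $\cB_j$. All derivatives are bounded uniformly in $n$. The same is true of $R^\chi_{L,\boldsymbol\eta}$ as a function of $\boldsymbol\eta$ and the bare parameters.
\item $\cT1=1$. For $s=L$, the constant term of $\cT O$ is at most $2\|O\|_{\rho_1;0}$, and the rest has $\|\cdot\|_{\rho_3;q}$ norm at most $\frac12\|O\|_{\rho_1;q}$. As a map from $q=1$ to $q=0$, $\cT$ is Lipschitz in $(V,\boldsymbol\eta)$. For $1\le s\le2L$ and $V\in\cB_2$, it is bounded from radius $\rho_2$ to radius $\rho_1$.
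\item $R_{s,\boldsymbol\eta}R_{s',\boldsymbol\eta'}=R_{ss',\boldsymbol\eta''}$, where $(ss')^{\boldsymbol\eta''}=s^{\boldsymbol\eta}s'^{\boldsymbol\eta'}$. The maps $\cT$ compose in the same way.
\end{enumerate}
\end{lemma}

\begin{proof}
All internal and external momenta in \eqref{eq:R} lie in $B$, so the maps respect null kernels. Take $\rho_1=\delta+3$, so that Lemma~\ref{lem:tree} gives convergence at radius $1$.

The multiplier $\theta D^{-1}MD$ has a kernel whose weighted $L^1$ norm is at most a constant $C_0$ independent of $s$. Substituting $MD\Psi$ therefore multiplies the norm of a kernel of degree $m$ by at most $C_0^ms^{z+3-m\Delta}$ for a potential, and by at most $C_0^ms^{-m\Delta}$ for an observable. It also divides distances by at least $s$. A derivative in $s$ or $\boldsymbol\eta$ costs a power of $m$ and a power of the diameter. Take $\rho_{j+1}=2C_0\rho_j+\delta+2$ and then $L$ large. The spare radius and weight absorb these factors, which proves the first two statements.

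For the third, completing the square gives
\[
\big(\log\mu_\Gamma*e^{W+\ip\cdot{Q\cdot}/2}\big)(\Psi)=\tfrac12\ip\Psi{QJ\Psi}+\big(\log\mu_{J\Gamma}*e^W\big)(J\Psi),\qquad J=(1-Q\Gamma)^{-1}.
\]
Order by order this is the summation of chains of quadratic vertices in connected graphs, and both sides converge. Label three successive pairs $(A,K)$ by $0,1,2$, in common units, and put $S_{ab}=K_bA_b+(1-K_b)A_a$. Then \eqref{eq:MQG} gives $J=(1-Q_{01}\Gamma_{12})^{-1}=S_{01}S_{12}/(A_1S_{02})$, and hence
\[
M_{01}JM_{12}=M_{02},\qquad Q_{12}+M_{12}^2JQ_{01}=Q_{02},\qquad\Gamma_{01}+M_{01}^2J\Gamma_{12}=\Gamma_{02}.
\]
This is the composition law. Differentiating in the direction $O$ gives the one for $\cT$.
\end{proof}

\section{Local and irrelevant parts}\label{sec:loc}

\subsection{Localization}

By the symmetries, the quadratic part of $V\in\cB_1$ is $-\sum_i\int\bar\psi_i\Sigma\psi_i$ with $\Sigma$ odd in $p$, and
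\[
\Sigma(p)=\nu\,\sigma\cdot\bk+\zeta_1(-i\omega)+\zeta_2h(\bk)+O(|p|_*^4),\qquad\nu,\zeta_1,\zeta_2\in\bR .
\]
On constant fields the quartic part is a combination of the terms $N_iN_j$ and $\bS_i\cdot\bS_j$. Since
\begin{equation}\label{eq:fierz}
\bS_i^2=-3N_i^2,
\end{equation}
it equals $-\int P_u$ for a unique $u\in\bR^3$. Let $\Loc V$ be the sum of these local terms. The functionals $\nu,\zeta_1,\zeta_2,u$ are bounded uniformly in $n$. Indeed, the norm sums over $j$ at fixed $i$, so it controls $n-1$ times the coefficients of the terms with $i\neq j$.

Let $T_0$ be the linearization of $R_{L,0}$ at $V=0$. Since tadpoles vanish, $T_0$ preserves the local terms. It multiplies $\nu$ by $L^2$ and leaves $\zeta$ and $u$ unchanged.

\begin{lemma}\label{lem:irr}
$\|(1-\Loc)T_0V\|\le CL^{-1}\|V\|$, with $C$ independent of $L$.
\end{lemma}

\begin{proof}
The determinant bound does not depend on $L$, so $W=\mu_\Gamma*V$ satisfies $\|W\|_{1,1}\le\|V\|$. It remains to rescale $W$. Terms of degree $m\ge6$ gain a factor $C^mL^{6-3m/2}$.

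For $m=2,4$, apply $\theta$ to every field after rescaling, and Taylor expand in the relative positions $(\tau/L^3,\bx/L)$. For $m=4$ the zeroth order is the local part, and the remainder carries a factor $L^{-1}\diam$. For $m=2$ expand to third order. The monomials $\tau^a\bx^{\mathbf a}$ with $3a+|\mathbf a|\le3$ give the local part. The other monomials and the remainder carry a factor at most $L^{-4}(1+\diam)^4$, against the prefactor $L^3$. The powers of the diameter are absorbed by the weight, because $(1+r)^4e^{(r/L)^{1/3}}\le Ce^{r^{1/3}}$ for $L\ge8$.
\end{proof}

Fix $L$ so that Lemma~\ref{lem:R} holds and $CL^{-1}\le\frac12$ in Lemma~\ref{lem:irr}. Put $\ell=\log L$.

\subsection{A normal form}\label{sec:normal}

We have $\zeta_i(R_{s,\boldsymbol\eta}0)=s^{-\eta_i}-1$. By the implicit function theorem, the condition $\zeta(R_{L,\boldsymbol\eta}V)=0$ determines a unique small $\boldsymbol\eta(V)$. Define
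\[
\cR V=R_{L,\boldsymbol\eta(V)}V\qquad\text{on}\qquad\cB^0=\{V\in\cB_1:\zeta(V)=0\},
\]
and define $\cR^\chi$ similarly. These maps are smooth, with bounds uniform in $n$, on a ball independent of $n$.

Use the coordinates $(u,\nu,w)$ on $\cB^0$, with $w=(1-\Loc)V$. The derivative of $\cR$ at $0$ is block triangular, with diagonal blocks $1$, $L^2$ and $T$, where $\|T\|\le\frac12$. Subtracting from $u$ and $\nu$ bounded linear functionals of $w$, given by Neumann series, yields coordinates $(\hat u,\hat\nu,w)$ in which it is block diagonal.

The operator $1-L^2\oplus T$ is invertible. So there are homogeneous polynomials $Y_2,Y_3$ of degrees $2,3$ such that the graph $(\hat\nu,w)=Y_2(\hat u)+Y_3(\hat u)$ is invariant up to fourth order. Put
\[
\tilde y=(\tilde\nu,\tilde w)=(\hat\nu,w)-Y_2(\hat u)-Y_3(\hat u).
\]
By Taylor's theorem $\cR$ takes the form
\begin{equation}\label{eq:nf}
\hat u'=\hat u+B_2(\hat u)+B_3(\hat u)+\mathsf r,\qquad\tilde y'=(L^2\oplus T)\tilde y+\mathsf r',
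\end{equation}
where $B_k$ is homogeneous of degree $k$, and both remainders satisfy
\begin{equation}\label{eq:rem}
|\mathsf r|\le C\big(|\hat u|^4+|\hat u||\tilde y|+|\tilde y|^2\big),\qquad|\partial_{\hat u}\mathsf r|\le C(|\hat u|^3+|\tilde y|),\qquad|\partial_{\tilde y}\mathsf r|\le C(|\hat u|+|\tilde y|).
\end{equation}
Likewise $\boldsymbol\eta(V)=\boldsymbol\eta^{(2)}(\hat u)+O(|\hat u|^3+|\tilde y|)$, with $\boldsymbol\eta^{(2)}$ quadratic. All the polynomials are bounded uniformly in $n$.

\section{The flow of the marginal couplings}\label{sec:beta}

\begin{proposition}\label{prop:beta}
The $(g,\lambda,\kappa)$ components of $B_2$ are
\begin{equation}\label{eq:B2}
B_2(u)=\frac\ell{\pi^2}\Big(\frac{g\kappa}n,\ -\frac{\kappa^2}{2n},\ \frac{\kappa(g-\kappa)}3+\frac{\kappa^2}{6n}\Big).
\end{equation}
There are constants $\alpha_1>0$, $\alpha_2$ and $b$, with $b\ge\alpha:=\alpha_1-\alpha_2>0$, such that on the plane $\kappa=g$, as $n\to\infty$,
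\[
B_3^g\to\ell bg^3,\qquad B_3^\lambda\to\ell\alpha g^2\lambda,\qquad\eta_i^{(2)}\to\alpha_ig^2 .
\]
\end{proposition}

\begin{proof}
\emph{Reduction to Feynman graphs.}
Start from the local potential with couplings $u$ and with $\nu$ equal to the first component of $Y_2(u)$. Let $u_j$ be the quartic couplings after $j$ steps, and let a superscript $(k)$ denote the Taylor term of degree $k$ in $u$. Along this orbit $\tilde\nu^{(2)}=0$, $\tilde w^{(2)}$ decays geometrically, and $\tilde w^{(3)}$ is bounded. Hence \eqref{eq:nf} gives, uniformly in $j$ and $n$,
\begin{equation}\label{eq:growth}
u_j^{(2)}=jB_2(u)+O(|u|^2),\qquad u_j^{(3)}=jB_3(u)+O\big(|u|^3+j^2|u||B_2(u)|\big).
\end{equation}
Similarly, the second order part of the sum of the first $j$ values of $\boldsymbol\eta$ is $j\boldsymbol\eta^{(2)}(u)+O(|u|^2)$.

Along the orbit $\boldsymbol\eta=O(|u|^2)$. To third order, its only effect on the quartic couplings is the factor $L^{z+3-4\Delta}=L^{-\eta_1-\eta_2}$ at each step. Quadratic vertices of order $|u|^2$ can enter only on external legs, where they give zero because $\Gamma$ vanishes at $p=0$. With $\boldsymbol\eta=0$, the $j$ steps combine into a single one with covariance
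\[
\Gamma=\varphi/A,\qquad\varphi(p)=K(p)-K(\Lambda^3\omega,\Lambda\bk),\qquad\Lambda=L^j .
\]
Let $\zeta_1,\zeta_2$ be the kinetic coefficients of the second order self-energy computed with this $\Gamma$. The sum of the first $j$ values of $\ell\eta_i$ is then $\zeta_i+O(|u|^3)$. Up to $O(|u|^4)$, $u_j$ is $(1-\zeta_1-\zeta_2)u$ plus the one-particle irreducible graphs of orders two and three at zero external momentum. I draw each interaction as a line joining two bilinears.

\emph{Second order.}
The function $\varphi$ depends only on $\omega^2+E^2$, where $E=|\bk|^3$, and $|\bk|^2d|\bk|=dE/3$. Therefore
\begin{equation}\label{eq:shell}
\int\frac{d^4p}{(2\pi)^4}\,\Gamma(p)\otimes\Gamma(p)=a\Big(-1\otimes1+\frac13\sum_k\sigma_k\otimes\sigma_k\Big),\qquad a=\frac{\log\Lambda}{8\pi^2}+O(1).
\end{equation}
In particular $\int\Gamma^2=0$ and $\int\Gamma\sigma_k\Gamma=-\frac43a\sigma_k$.

For an interaction $\frac12\sum_cu_cO_c^2$ with $O_c=\bar\psi J_c\psi$, the second order correction is the integral over $p$ of
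\[
\sum_{c,e}u_cu_e\Big\{\tfrac12\tr(J_c\Gamma J_e\Gamma)\,O_cO_e-O_c\,\bar\psi J_e\Gamma J_c\Gamma J_e\psi+\tfrac14\big(\bar\psi[J_c\Gamma J_e-J_e\Gamma J_c]\psi\big)^2\Big\}.
\]
For $\frac12\sum_{i,k}(g_{ik}N_iN_k+\kappa_{ik}\bS_i\cdot\bS_k)$ this gives $\delta g_{ik}=-4a\kappa_{ik}^2$ and
\[
\delta\kappa_{ik}=a\Big[-\tfrac83\sum_l\kappa_{il}\kappa_{lk}+\tfrac43\kappa_{ik}(g_{ii}+g_{kk}-\kappa_{ii}-\kappa_{kk})-\tfrac83g_{ik}\kappa_{ik}+4\kappa_{ik}^2\Big].
\]
Insert $g_{ik}=g\delta_{ik}+\lambda/n$ and $\kappa_{ik}=\kappa/n$. By \eqref{eq:fierz}, the term $-\frac83a(g\kappa/n)\delta_{ik}$ in $\delta\kappa_{ik}$ is a change $8ag\kappa/n$ in $g$. Comparing with \eqref{eq:growth} as $j\to\infty$ gives \eqref{eq:B2}.

\emph{Third order: the limit $n\to\infty$ at fixed $j$.}
Delete the $\lambda$- and $\kappa$-lines of a graph, and call the remaining components clusters. Each cluster carries a single copy index. Each deleted line has a factor $1/n$, and each cluster without external legs has a factor $n$. So a graph contributes to the limit only if the clusters and the deleted lines form a tree. A leaf without external legs is an expectation of $N_i$ or $\bS_i$, which vanishes by symmetry.

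Thus $\zeta_1$, $\zeta_2$ and the $g$-component of $u_j^{(3)}$ tend to their values for a single copy. The $\lambda$-component comes from chains of clusters joined by lines of zero momentum. By rotation invariance all these lines are $\lambda$-lines.

Since $\int\Gamma^2=0$, the density bubble at zero momentum vanishes at orders $1$ and $g$, and so does the correction of order $g$ to a density vertex. Let $v$ be the correction of order $g^2$ to a density vertex at zero momentum. The $\lambda$-component of $u_j^{(3)}$ then tends to
\begin{equation}\label{eq:lam3}
\lambda(2v-\zeta_1-\zeta_2).
\end{equation}

\emph{Third order: a single copy.}
Each graph has two open Fermion lines. The graphs in which one interaction line separates them sum to $2gv$, for the reasons just given. In every other graph, both open lines carry at least two ends of interaction lines. If one of them carries exactly two, the sum over their two orders contains the factor $\Gamma(p)+\Gamma(-p)=0$.

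The only graphs left are those with three rungs. Let their momenta be $p_1+p_2+p_3=0$. Summing over the orders along either line gives
\[
\Theta=-\sum_{k<l}\{\Gamma(p_k),\Gamma(p_l)\},
\]
and the correction to the interaction is $\frac1{12}g^3\int(\bar\psi\Theta\psi)^2$. For two components, $(\bar\psi\Theta\psi)^2=N^2\det\Theta$. Now $\Gamma=i\Gamma_0+\boldsymbol\Gamma\cdot\sigma$ with real $\Gamma_0$ and $\boldsymbol\Gamma$. Hence $\Theta=\Theta_0+i\boldsymbol\Theta\cdot\sigma$ with real $\Theta_0$ and $\boldsymbol\Theta$, and $\det\Theta=\Theta_0^2+|\boldsymbol\Theta|^2$. The $g$-component of $u_j^{(3)}$ therefore tends to
\begin{equation}\label{eq:g3}
g(2v-\zeta_1-\zeta_2)+\frac{g^3}6\int\det\Theta,\qquad\det\Theta\ge0 .
\end{equation}

Appendix~\ref{app:2loop} shows that
\begin{equation}\label{eq:2loop}
\zeta_i=g^2(\alpha_i\log\Lambda+O(1)),\qquad v=\zeta_1+O(g^2),\qquad\alpha_1>0,\qquad\alpha_1-\alpha_2>0 .
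\end{equation}
For $\kappa=g$, $B_2(u)\to0$ as $n\to\infty$. Let $n\to\infty$ in \eqref{eq:growth}, divide by $j$, and let $j\to\infty$. This shows that the limits in the proposition exist and have the stated values, with $b=\alpha+\lim_j(6j\ell)^{-1}\int\det\Theta\ge\alpha$.
\end{proof}

\section{The fixed point and the critical trajectory}\label{sec:FP}

\subsection{The fixed point}

Write $\hat u=(g,\lambda,\kappa)$. With $\bar g,\bar\lambda$ as in \eqref{eq:approx} and a large constant $C_*$, set
\[
\xi_1=ng-\bar g,\qquad\xi_2=n\lambda-\bar\lambda,\qquad\xi_3=C_*n(\kappa-g),\qquad\xi_4=n^3\tilde\nu,\qquad y=n^3\tilde w .
\]
Define $E_1,\dots,E_5$ by writing $\cR$ as
\begin{equation}\label{eq:scaled}
\xi_i'=(1+\epsilon_ic_i)\xi_i+\epsilon_iE_i(\xi,y)\quad(i=1,\dots,4),\qquad y'=Ty+E_5(\xi,y),
\end{equation}
where
\[
(\epsilon_i)=(n^{-2},n^{-2},n^{-1},1),\qquad(c_i)=\Big(\ell b\bar g^2,\ \ell\alpha\bar g^2,\ -\frac{\ell\bar g}{3\pi^2},\ L^2-1\Big).
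\]
All the $c_i$ are positive. Put $c_5=1$.

On $\kappa=g$, the first two right hand sides of \eqref{eq:trunc} are $n^{-3}$ times $b(ng)^2\xi_1$ and $\alpha(ng)^2\xi_2$. By Proposition~\ref{prop:beta} and \eqref{eq:rem}, on bounded sets and up to terms that are $o(1)$ in $C^1$ as $n\to\infty$:
\begin{itemize}
\item $E_1$ and $E_2$ are polynomials vanishing to second order at $\xi=0$, plus $\xi_3/C_*$ times polynomials with bounded coefficients;
\item $E_3$ is a polynomial vanishing to second order at $\xi=0$;
\item $E_4$ and $E_5$ are zero.
\end{itemize}
Choose $C_*$ large, then $r$ small, then $n$ large. On the box $\mathcal Q=\{\max(|\xi_i|,\|y\|)\le r\}$, with the maximum norm,
\begin{equation}\label{eq:lip}
\operatorname{Lip}(E_i)\le c_i/4,\qquad E_i(0)=o(1).
\end{equation}
On the larger set where $|\xi_1|,|\xi_2|,|\xi_3|\le r$ and $|\xi_4|+\|y\|=O(n)$, \eqref{eq:rem} gives
\begin{equation}\label{eq:large}
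|E_i|\le\frac{c_ir}3+\frac{C(|\xi_4|+\|y\|)}n\quad(i\le3),\qquad|E_4|,\|E_5\|\le\frac{C(1+|\xi_4|+\|y\|)}n .
\end{equation}

The fixed points of \eqref{eq:scaled} are those of
\[
\xi_i\mapsto\frac{\xi_i-\epsilon_iE_i(\xi,y)}{1+\epsilon_ic_i},\qquad y\mapsto Ty+E_5(\xi,y).
\]
By \eqref{eq:lip}, this map sends $\mathcal Q$ into itself and is a contraction with some constant $k_n<1$. So $\cR$ has a unique fixed point $V^*$ in $\mathcal Q$. By \eqref{eq:lip} again, its coordinates are $o(1)$.

By Lemma~\ref{lem:R}, $V^*\in\cB_3$, with norm $O(1/n)$. Moreover $V^*=-\int P_{u^*}+O(n^{-2})$ with $nu^*\to(\bar g,\bar\lambda,\bar g)$. Put $\boldsymbol\eta^*=\boldsymbol\eta(V^*)$, $\eta=\eta_1^*$ and $z=3+\eta_1^*-\eta_2^*$. Proposition~\ref{prop:beta} then gives \eqref{eq:exponents}.

\subsection{Tuning the Hamiltonian}

Let $V_0$ be minus the bare interaction in \eqref{eq:H}, integrated over $\tau$. Put $V_1=\cR^\chi V_0$ and $V_{j+1}=\cR V_j$.

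\begin{proposition}\label{prop:orbit}
There are real bare parameters of order $1/n$ such that $\|V_j\|\le C/n$ for all $j\ge1$, and $V_j\to V^*$ geometrically.
\end{proposition}

\begin{proof}
To first order in the bare parameters $(u,\nu)$, the coordinates $(\hat u,\hat\nu,w)$ of $V_1$ are $(u,L^2\nu,0)$. By the inverse function theorem, any bounded value $\xi^1$ of its coordinates $\xi$ is attained by bare parameters of order $1/n$ that depend continuously on $\xi^1$. The remaining coordinate then satisfies $\|y^1\|\le\frac34C_1n$, where for large $n$ the constant $C_1$ does not depend on the bound on $\xi_4^1$.

Put $t_j=(3/4)^j$. Consider the sequences $(\xi^j)_{j\ge1}$ with
\[
|\xi_i^j|\le\tfrac r2(1+t_j)\quad(i\le3),\qquad|\xi_4^j|\le\tfrac r2+C_2t_j .
\]
They form a convex set that is compact in the product topology. Given such a sequence, define $y^j$ by the second equation of \eqref{eq:scaled}. By \eqref{eq:large} and induction, $\|y^j\|\le\frac r2+C_1nt_j$. Now replace $\xi_i^j$ by
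\[
\frac{\xi_i^{j+1}-\epsilon_iE_i(\xi^j,y^j)}{1+\epsilon_ic_i}.
\]
This is a continuous map, and it preserves the set. For $i=4$ this follows from \eqref{eq:large} if $C_2$ is a large multiple of $C_1$. For $i\le3$ we have $|E_i|\le c_ir/2+Ct_j$, and $\epsilon_iCt_j\le rt_j/8=\frac r2(t_j-t_{j+1})$.

The Schauder--Tychonoff theorem gives a fixed point of this map, which is an orbit of $\cR$. For large $j$ the orbit lies in $\mathcal Q$. Let $d_j$ be the supremum over $k\ge j$ of the distance from $V_k$ to $V^*$ in the coordinates $(\xi,y)$. Using \eqref{eq:lip} backwards for $\xi$ and forwards for $y$ gives $d_{j+1}\le k_nd_j$.
\end{proof}

\subsection{The continuous flow}

\begin{proposition}\label{prop:cont}
$R_{s,\boldsymbol\eta^*}V^*=V^*$ for $1\le s\le L$. Moreover $V^*$ is a fixed point of \eqref{eq:pol}, modulo constants and on fields with momenta in $B$, where
\begin{equation}\label{eq:XYC}
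\begin{gathered}
X=z\tau\partial_\tau+\bx\cdot\nabla+\Delta,\qquad Y=-i\omega\eta_1^*+\eta_2^*h,\\
\mathsf C=-\frac{(z\omega\partial_\omega+\bk\cdot\nabla_\bk)K}A-\frac{K(1-K)Y}{A^2}.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
We have $R_{1,\boldsymbol\eta}V^*=V^*$. So $\zeta(R_{s,\boldsymbol\eta}V^*)/\log s$ is smooth for $1\le s\le2$. It differs by $O(1/n)$ in $C^1$ from the function with components $(s^{-\eta_i}-1)/\log s$. Hence it has a unique small zero $\boldsymbol\eta(s)$, which is continuous on $[1,2]$.

Let $W=R_{s,\boldsymbol\eta(s)}V^*\in\cB^0$. The composition law gives $R_{L,\boldsymbol\eta^*}W=W$, and so $\cR W=W$. For $s$ near $1$, $W$ lies in $\mathcal Q$, and therefore $W=V^*$.

Composing $k$ steps of size $s^{1/k}$ and using uniqueness shows that $\boldsymbol\eta(s)=\boldsymbol\eta(s^{1/k})$. Letting $k\to\infty$, $\boldsymbol\eta(s)$ is a constant $\boldsymbol\eta$. Composing further steps gives $R_{s,\boldsymbol\eta}V^*=V^*$ up to $s=L$, and this forces $\boldsymbol\eta=\boldsymbol\eta^*$.

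Finally let $s=e^t$. To first order in $t$, \eqref{eq:MQG} gives
\[
D=1-tX,\qquad M=1+t(1-K)A^{-1}Y,\qquad Q=tY,\qquad\Gamma=t\mathsf C .
\]
The derivative of \eqref{eq:R} at $t=0$ is therefore the right hand side of \eqref{eq:pol}.
\end{proof}

\section{Correlation functions}\label{sec:corr}

Let $\cT_k$ be the map on observables at step $k$ of the orbit of Proposition~\ref{prop:orbit}. Define $\cE_j(O)$ as the limit, as $k\to\infty$, of the constant term of $\cT_k\cdots\cT_jO$. Define $\cE_*$ in the same way from the map $\cT_*$ of the fixed point. By Lemma~\ref{lem:R} the nonconstant part is halved at each step. So these limits exist and are bounded by $C\|O\|_{\rho_1;0}$. Also $\cE_j(O)\to\cE_*(O)$ as $j\to\infty$ if $\|O\|_{\rho_1;1}<\infty$.

For Schwartz functions $f_1,\dots,f_m$ write $O_f=\Psi(f_1)\cdots\Psi(f_m)$. Correlations with odd $m$ vanish, so I take $m$ even.

\subsection{The thermodynamic limit}

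\begin{lemma}\label{lem:vol}
$\cG_m^{\beta,\sL}(f)\to\cE_0(O_f)$ as $\beta,\sL\to\infty$.
\end{lemma}

\begin{proof}
The Dyson series writes $\cG_m^{\beta,\sL}(f)$ as the Grassmann expectation of $O_f$ with interaction $V_0$ and the thermal covariance, whose symbol is $\chi^2/A$. Weyl ordering corresponds to the symmetric value of the covariance at equal times.

Apply the steps \eqref{eq:R} on the space-time torus, with the same values of $\boldsymbol\eta$ as in infinite volume. After the first step there are finitely many modes. Stop after $J$ steps, when one of the rescaled periods first falls below $\pi$. No antiperiodic mode then lies in $B$, so the expectation is the constant term of the observable. Note that $J\to\infty$ as $\beta,\sL\to\infty$, and that the smaller period before step $k$ is $\Lambda_k\ge\pi L^{J-k-1}$.

On the torus $\Gamma$ is replaced by its antiperiodization $\Gamma^{\rm per}$. In the tree formula of Appendix~\ref{app:det}, unfold the sums over periods along the tree lines. This gives the infinite-volume formula, for kernels on $\bR^4$, except that the Pfaffians contain $\Gamma^{\rm per}$. The same bounds apply, because $\Gamma^{\rm per}$ has determinant bound $\delta$.

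To compare the two formulas, distinguish two cases. If all the points involved have diameter at most $\Lambda_k/2$, the entries of the two Pfaffians differ by at most $Ce^{-\Lambda_k^{1/3}}$. Interpolating linearly, the Pfaffians differ by at most this amount, times the number of entries, times the determinant bound for the remaining fields. The number of entries is absorbed by the spare radius in Lemma~\ref{lem:R}. If the diameter is larger, the spare weight gives a factor $e^{-c\Lambda_k^{1/3}}$.

Let $e_k$ be the distance of the torus potential from $V_k$, measured without imposing rotation invariance. Null kernels vanish on the torus modes in $B$, so they may be added freely. We obtain $e_0=0$ and
\[
e_{k+1}\le Ce_k+Cn^{-1}e^{-c\Lambda_k^{1/3}}.
\]
Since $\Lambda_k$ grows geometrically in $J-k$, this gives $e_k\le C'/n$ for all $k\le J$, and $e_k\to0$ for each fixed $k$. So every step converges, and its normalization is nonzero.

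In the same way, the torus version of $\cT_k$ differs from $\cT_k$ by $O(e_k+\Lambda_k^{-1})$ as a map from $q=1$ to $q=0$. Both versions satisfy the bounds of Lemma~\ref{lem:R}, so the claim follows by dominated convergence.
\end{proof}

\subsection{The scaling limit}

Suppose that all the $\hat f_i$ are supported where $K=1$. Then the fields in $O_f\circ D^{-1}$ have momenta where $\Gamma=0$ and $M=1$, so
\begin{equation}\label{eq:transport}
\cT(O_f\circ D^{-1})=O_f .
\end{equation}
Let $D_s$ be the dilation by $s$ with exponents $\boldsymbol\eta^*$, and let $\cT_{*,s}$ be the corresponding map at $V^*$, for $1\le s\le L$. By Lemma~\ref{lem:R} and Proposition~\ref{prop:cont}, $\cT_{*,s}$ commutes with $\cT_*$. It is bounded and fixes constants, so $\cE_*(\cT_{*,s}O)=\cE_*(O)$ for polynomial $O$.

It follows from \eqref{eq:transport} that, for $f_i$ with compactly supported Fourier transforms,
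\[
\cS_m(f):=\cE_*(O_f\circ D_s^{-1})
\]
does not depend on $s$ once $s$ is large. This defines the correlation functions of $V^*$, and it proves \eqref{eq:cov}. If the supports lie in $|p|_*\le\mathsf R$, with $\mathsf R\geq1$, we may take $s$ of order $\mathsf R$. Hence
\begin{equation}\label{eq:temp}
|\cS_m(f)|\le(C\mathsf R^C)^m\prod_i\|f_i\|_{L^1}.
\end{equation}
A dyadic decomposition of each $f_i$ in momentum space extends $\cS_m$ to a tempered distribution.

Let $D^{(j)}$ be the product of the first $j$ dilations along the critical orbit. Since $\boldsymbol\eta(V_j)\to\boldsymbol\eta^*$ geometrically, $D^{(j)}$ differs from $D_{L^j}$ by a multiplicative constant and a dilation of time, both of which converge. Their limits define $a_1$ and $a_2$. For $f$ as in \eqref{eq:transport},
\[
\cE_0\big(O_f\circ(D^{(j)})^{-1}\big)=\cE_j(O_f)\to\cE_*(O_f).
\]
The rescaled functions $\cG_m$ in Theorem~\ref{thm:main} also satisfy \eqref{eq:temp}, uniformly in $s\ge1$. To see this, use \eqref{eq:transport} for as many steps as the supports allow (possibly none), and then use the bound on $\cE_j$. These functions are therefore equicontinuous, and they converge to $\cS_m$ along $s=L^j$. Equicontinuity and \eqref{eq:cov} extend the convergence to all $s\to\infty$.

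Translation and rotation invariance hold at every step. Gibbs states of a self-adjoint Hamiltonian are reflection positive for fields at times in $(0,\beta/2)$, and this property passes to both limits.

\subsection{The limit is not quasi-free}

Let $\cT_{\rm f}$ and $\cE_{\rm f}$ be the maps for $V=0$ and $\boldsymbol\eta=0$, so that $\cE_{\rm f}$ is Gaussian. Then
\[
\cE_*(O)-\cE_{\rm f}(O)=\sum_{j\ge0}\cE_*\big((\cT_*-\cT_{\rm f})\cT_{\rm f}^jO\big).
\]
Recall that $V^*=-\int P_{u^*}+O(n^{-2})$ and $\boldsymbol\eta^*=O(n^{-2})$. Up to an error $O(n^{-2})\|O\|_{\rho_1;1}$, we may replace $\cE_*$ by $\cE_{\rm f}$ on the right and keep only the term linear in $P_{u^*}$. Since $T_0$ fixes $\int P_{u^*}$, what remains is first order perturbation theory in $-\int P_{u^*}$.

So, as $n\to\infty$, $\cS_2$ tends to the kernel $G$ of $A^{-1}$. For four fields of one copy, $n$ times the truncated part of $\cS_4$ tends to $\bar g$ times the tree graph with one vertex $-\frac12N^2$ and four propagators $G$. This holds first for compact Fourier supports. The error bound grows polynomially in $\mathsf R$, as in \eqref{eq:temp}, so it holds for all Schwartz functions.

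Applying $A$ to one leg of the tree graph gives a product of three propagators, which does not vanish identically at distinct times. So neither does the tree graph. For large $n$ the same is true of the truncated part of $\cS_4$. This completes the proof of Theorem~\ref{thm:main}.\hfill$\square$

\section{Conclusions}

A short-range Fermionic Hamiltonian in three dimensions can thus have an interacting, scale-invariant ground state. The state is described by an exact fixed point of the Polchinski equation, and its exponents are produced by the interaction.

The result has limits. The fixed point has four unstable directions within its symmetry class, so it describes a multicritical point and not a phase. The number $n$ must be large, and I have not estimated how large. The model lives in the continuum, with a smooth form factor; a lattice version would have additional nodes and anisotropic marginal terms, whose flow would have to be computed. Since $z\ne1$, the limit is not Lorentz invariant, and the construction of a Lorentz invariant, reflection positive fixed point with a local kinetic term is not addressed here.

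\appendix

\section{Determinant bounds and the tree formula}\label{app:det}

A covariance has \emph{determinant bound} $\delta$ if, for any $r$ fields and any real unit vectors $e_1,\dots,e_r$, the Pfaffian of the matrix of their covariances, with entries multiplied by $e_k\cdot e_l$, is at most $\delta^r$ in absolute value. By the expansion of the Pfaffian of a sum, determinant bounds add when covariances are added.

If $\hat\Gamma$ is integrable, Gram's inequality gives $\delta^2\le C\int|\hat\Gamma|$. This covers \eqref{eq:MQG} and $MK'/A$, because $\int_B|p|_*^{-3}d^4p<\infty$. On an antiperiodic torus with both periods at least $\pi$, the Riemann sum obeys the same bound. Indeed, $|p|_*$ at each mode is at least a constant times its value anywhere in the cell centered at that mode.

For the thermal covariance $\chi^2/A$ I use the argument of \cite{BP}; see also \cite{PS}. Give the Fermions an extra index, on which the $e_k$ act. The Pfaffian is then the time-ordered free Gibbs expectation of $r$ field operators, each of norm at most $C$, averaged over orderings at equal times. H\"older's inequality for traces bounds it by $C^r$. The bound passes to infinite volume. I take $\delta$ large enough to cover all these cases and convex combinations of $\Gamma$ and $\Gamma^{\rm per}$.

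\begin{proof}[Proof of Lemma~\ref{lem:tree}]
The Battle--Brydges--Federbush formula (see \cite{Les} and \cite[Appendix~D]{GMR}) writes the truncated expectation of $k$ monomials as a sum over sets of $k-1$ contractions that connect them into a tree. Each term is the product of the corresponding covariances, times the average under a probability measure of a Pfaffian of the above form in the remaining integrated fields.

The diameter of all the points is at most the sum of the diameters of the monomials and the lengths of the tree lines. So the weights are submultiplicative. Root the tree at the field that is held fixed in the norm, and sum over positions and indices from the leaves inwards. Each line gives $\|\Gamma\|_\gamma$, and each vertex gives the norm of its kernel. No factor of $n$ appears.

There are $(k-2)!/\prod_j(d_j-1)!$ trees with degrees $d_j$. A field not on a tree line is either external, with weight $\rho'$, or in the Pfaffian, with weight $\delta$. A vertex with $m$ fields therefore contributes
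\[
\sum_{d\ge1}\frac{m!}{(m-d)!\,(d-1)!}(\rho'+\delta)^{m-d}=m(\rho'+\delta+1)^{m-1}\le\rho^m .
\]
The remaining factor is $(k-2)!/k!\le1$. For $k=1$ only the determinant bound is needed. For observables, root the tree at the vertex $O$ and use $1+r\le Ce^{r^{1/3}}$.
\end{proof}

\section{The two-loop integrals}\label{app:2loop}

Here I prove \eqref{eq:2loop}. For a single copy, the second order self-energy is
\begin{equation}\label{eq:sunset}
\Sigma(x)=g^2\big[\Gamma(x)\tr(\Gamma(x)\Gamma(-x))-\Gamma(x)\Gamma(-x)\Gamma(x)\big]=-g^2\det\Gamma(x)\,\adj\Gamma(x).
\end{equation}
The second form uses the oddness of $\Gamma$ and the Cayley--Hamilton theorem.

Let $|x|_*=|\tau|^{1/3}+|\bx|$. The kernel $G$ of $A^{-1}$ is smooth away from $0$ and homogeneous of degree $-3$. For every $k$:
\begin{itemize}
\item $\Gamma$ is bounded for $|x|_*\le1$;
\item $|\Gamma-G|\le C_k(|x|_*^{-k}+\Lambda^{-3})$ for $1\le|x|_*\le\Lambda$;
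\item $|\Gamma|\le C_k\Lambda^{-3}(|x|_*/\Lambda)^{-k}$ for $|x|_*\ge\Lambda$.
\end{itemize}

\subsection{The vertex correction}

Inserting a density at zero momentum replaces $\Gamma(p)$ by $\Gamma-\epsilon\Gamma^2$. So $v$ is the derivative of $\int\Sigma$, in the first form of \eqref{eq:sunset}, in the direction $-\Gamma(p)^2$. Shifting all three frequencies shows that $\zeta_1$ is its derivative in the direction $i\partial_\omega\Gamma$. The difference of the two directions is
\[
(i\partial_\omega\varphi)A^{-1}+(\varphi^2-\varphi)A^{-2}.
\]
In position space this has the form $F_1(x)+F_2(\tau/\Lambda^3,\bx/\Lambda)$, with fixed Schwartz functions $F_1,F_2$.

The bounds on $\Gamma$ show that $F_1$ and $F_2-F_2(0)$ contribute $O(g^2)$. By rotation invariance $F_2(0)$ is a multiple of the identity. Its contribution is a multiple of $\int(\Gamma(x)^2-\tr\Gamma(x)^2)dx$, which vanishes by \eqref{eq:shell}. Hence $v=\zeta_1+O(g^2)$.

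\subsection{The kinetic coefficients}

The coefficients $\zeta_1,\zeta_2$ are moments of $\Sigma$ of homogeneous degree $3$. Up to $O(g^2)$ they are the corresponding moments of $-g^2\det G\,\adj G$ over $1\le|x|_*\le\Lambda$. The integrands are homogeneous of degree $-6$. So $\zeta_i=g^2(\alpha_i\log\Lambda+O(1))$, and $g^2\alpha_i$ is $6$ times the absolutely convergent integral over $\bx$ at $\tau=1$.

At $\tau=1$ the spatial Fourier transforms of $G$ and $\adj G$ are $\frac12e^{-|\bq|^3}(1\pm\sigma\cdot\hat\bq)$. That of $\det G$ is
\[
\mathsf D(\bq)=\int\frac{d^3\bk}{(2\pi)^3}\,\frac{1-\hat\bk\cdot\hat\bk'}4\,e^{-|\bk|^3-|\bk'|^3}\ \ge0,\qquad\bk'=\bq-\bk .
\]
Expand the convolution of these transforms to third order in the external momentum, and average over directions. This gives
\[
\alpha_1=3\int\frac{d^3\bq}{(2\pi)^3}\,\mathsf D(\bq)e^{-|\bq|^3}>0,\qquad
\alpha_2=\frac3{30}\int\frac{d^3\bq}{(2\pi)^3}\,\mathsf D(\bq)\,\nabla^2\nabla\!\cdot\!\big(\hat\bq\,e^{-|\bq|^3}\big).
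\]
With $E=|\bq|^3$ we have, as distributions,
\[
\nabla^2\nabla\!\cdot\!\big(\hat\bq\,e^{-E}\big)=-8\pi\delta(\bq)+(-30+90E-27E^2)e^{-E}.
\]
Therefore
\[
\alpha_1-\alpha_2=\frac{\mathsf D(0)}{10\pi^2}+3\int\frac{d^3\bq}{(2\pi)^3}\,\mathsf D(\bq)\,e^{-E}\Big(2-3E+\frac9{10}E^2\Big).
\]
The polynomial changes sign, but its radial average does not. In the integral over $(\bk,\bq)\in\bR^6$, use the radial variable $W=|\bk|^3+|\bk'|^3+|\bq|^3$. The measure is $W\,dW$ times a positive measure on directions. The factor $1-\hat\bk\cdot\hat\bk'$ and the ratio $y=E/W$ depend only on the direction. Finally,
\[
\int_0^\infty We^{-W}\Big(2-3yW+\frac9{10}y^2W^2\Big)dW=2-6y+\frac{27}5y^2\ \ge\ \frac13 .
\]
Hence $\alpha_1-\alpha_2\ge\alpha_1/3>0$.

\end{document}
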